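\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\HZ}{H\Z}
\newcommand{\KK}{\Z\times BGL}
\newcommand{\Lmot}{L_{\mathrm{mot}}}
\newcommand{\Qfr}{Q^{\mathrm{fr}}}
\newcommand{\cl}[1]{\langle #1\rangle}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}
\newcommand{\he}{\simeq}
\newcommand{\dfn}{\textbf}
\DeclareMathOperator*{\colim}{colim}
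\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title[Postnikov sections of motivic spheres]{Postnikov Sections of Motivic Spheres and the Unstable Tower for $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

\section{Introduction}

The motivic spectral sequence
\[ H^p(X,\Z(-\tfrac q2))\Rightarrow K^{p+q}(X) \]
is usually built from the slice tower of the spectrum $KGL$. Its topological model has a more elementary source: the Postnikov tower of the space $\Z\times BU$, whose layers are the bottom Postnikov sections of the even spheres. Dugger \cite[Theorem 1.1]{D} showed that this description survives for $\Z/2$-spaces. He constructed functors $P_{2n}$ which kill the representation spheres larger than $S^{2n,n}$. He proved that $P_{2n}(S^{2n,n})$ is an equivariant Eilenberg-MacLane space, and that it is the fiber of $P_{2n}(\Z\times BU)\ra P_{2n-2}(\Z\times BU)$. He also pointed out that no such theorem was known for motivic spaces.

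We prove one here. It holds over every field and over $\Spec\Z$, with no primes inverted, and Dugger's theorem is its real realization. We also determine the higher Postnikov sections of $S^{2n,n}$ for exactly as long as they remain $H$-spaces. Both results come from a Freudenthal theorem for $\mathbb P^1$-suspension, which we prove in every characteristic and without assuming simple connectivity.

\medskip

For $p\geq q\geq 0$ put $S^{p,q}=S^{p-q}\wedge\Gm^{\wedge q}$. Let $L^{p,q}$ be the localization of motivic spaces over a base $S$ which inverts the projections $S^{p,q}\times U\ra U$ for all smooth $U$. A space $X$ is \dfn{$(p,q)$-acyclic} if $L^{p,q}X\he *$. These are the weakly $S^{p,q}$-cellular spaces of \cite{ABH}. Let $P_{2n}$ be the localization which inverts these projections for both $S^{2n+1,n}$ and $S^{2n+1,n+1}$, the two smallest spheres beyond $S^{2n,n}$.

We write $\one$ for the sphere spectrum, $f_j$ for the $j$-effective cover, and $K(\Z(n),2n)$ for $\Omega^\infty\Sigma^{2n,n}\HZ$. The Bott element gives maps $\beta^n\colon S^{2n,n}\ra\KK$. Call a scheme \dfn{admissible} if it is smooth over a field or over a Dedekind domain of mixed characteristic.

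\begin{thm}\label{th:main}
Over an admissible base, and for every $n\geq1$,
\begin{enumerate}[(a)]
\item $P_{2n}(S^{2n,n})$ is equivalent to $K(\Z(n),2n)$, and
\item $P_{2n}(S^{2n,n})\stackrel{\beta^n}{\lra}P_{2n}(\KK)\lra P_{2n-2}(\KK)$ is a fiber sequence.
\end{enumerate}
\end{thm}

\begin{cor}\label{co:tower}
The tower $\{P_{2n}(\KK)\}$ has layers $K(\Z(n),2n)$ and limit $\KK$. Each Adams operation $\psi^k$ acts on the tower, and it induces multiplication by $k^n$ on the $n$th layer.
\end{cor}

Part (a) is the first case of a longer pattern. The functor $L^{m+1,m+1}$ discards all weights above $m$, and we have the following.

\begin{thm}\label{th:range}
Let the base be admissible and nonempty, and let $m\geq n\geq1$.
\begin{enumerate}[(a)]
\item If $m<2n$ then $L^{m+1,m+1}(S^{2n,n})\he\Omega^\infty\Sigma^{2n,n}(\one/f_{m-n+1}\one)$.
\item If $m\geq 2n$ then $L^{m+1,m+1}(S^{2n,n})$ is not an $H$-space.
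\end{enumerate}
\end{thm}

Write $QX=\Omega^\infty\Sigma^\infty X$ for stabilization with respect to $\mathbb P^1$. The engine behind both theorems is this:

\begin{thm}\label{th:freud}
Let $k$ be a perfect field of any characteristic, let $p>q\geq1$, and put $a=\min(2p-1,p+2q-1)$. If $X$ is a pointed $(p,q)$-acyclic space over $k$, then the fibers of
\[ X\ra QX \qquad\text{and}\qquad X\ra\Omega^{2,1}\Sigma^{2,1}X \]
are $(a,2q)$-acyclic.
\end{thm}

This is the whole range in which the statement has content. If $p=q$ then $a<2q$ and there is no sphere $S^{a,2q}$, while for $q=0$ the statement only repeats Morel's connectivity theorem. By Theorem~\ref{th:range}(b), the weight $2q$ cannot be raised.

There is also a version over an arbitrary base. Let $\Qfr X$ be the underlying space of the free framed motivic space on $X$ \cite{E1}. It agrees with $QX$ when $X$ is connected and the base is a perfect field.

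\begin{thm}\label{th:framed}
Let $p,q,a$ be as above. Over any Noetherian base of finite dimension, the map $S^{p,q}\ra\Qfr S^{p,q}$ has $(a,2q)$-acyclic fiber and is an $L^{a,2q}$-equivalence.
\end{thm}

The idea behind Theorem~\ref{th:freud} is geometric. By the theorem of Garkusha and Panin, a point of $Q(S^{2n,n})$ is a finite subscheme of $\A^m$ together with $n+m$ equations for it. The subschemes of length at most one account for $S^{2n,n}$ itself, up to cells of high weight. After a generic affine perturbation of the equations, subschemes of greater length occur only in codimension $2n$. This count is the same in every characteristic.

Some restriction on the base is needed in Theorem~\ref{th:main}, since part (a) fails for a normal surface singularity (Example~\ref{ex:singular}). Three questions are not settled here: Theorem~\ref{th:main} over general regular bases, Theorem~\ref{th:freud} over imperfect fields, and whether $\Qfr$ can be replaced by $Q$ in Theorem~\ref{th:framed} over $\Spec\Z$.

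\subsection{Related work}
Voevodsky \cite{V} showed in characteristic zero that the cofiber of $S^{2n,n}\ra K(\Z(n),2n)$ has weight greater than $n$. Levine \cite{Le} computed the slices of $KGL$ and the zero slice of $\one$ over perfect fields. An unstable slice filtration was studied by Pelaez \cite{P}.

The closest earlier result is due to Asok, Bachmann and Hopkins \cite{ABH}. They proved Theorem~\ref{th:freud}, with the same bound, when $q\geq2$, $p-q\geq2$ and $k$ has characteristic zero. They also proved a version in positive characteristic with the characteristic inverted, and they note that unpublished work of Morel should allow $q=1$. For $n\geq 2$, the characteristic zero field cases of Theorems~\ref{th:main} and~\ref{th:range} can be deduced from their paper. Their argument uses symmetric powers, convergence of the slice tower and the norm residue theorem. Our proof of Theorem~\ref{th:freud} uses none of these. We know of no earlier integral suspension theorem in positive or mixed characteristic.

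To reach mixed characteristic we use recent preprints of Bachmann, Elmanto and Morrow \cite{BEM}, of Bouis and Kundu \cite{Bo,BK}, and of Bachmann and Hopkins \cite{BHp}. What we take from them is listed in Theorem~\ref{th:inputs}. Theorems~\ref{th:freud} and~\ref{th:framed} do not depend on it.

Several techniques are borrowed. The calculus of section~\ref{se:post} adapts \cite{F}, \cite{ABFJ} and \cite{ABH}, and versions of Lemmas~\ref{le:decouple}, \ref{le:loops} and~\ref{le:gmloops} and Proposition~\ref{pr:infloop} appear in \cite{ABH}. Reduction to residue fields follows \cite[Appendix B]{BHy}. Filtering by the number of points is modeled on Segal's configuration spaces \cite{S}. Bachmann and Elmanto \cite{BE} used the geometry of framed correspondences in a related way to compute the zero slice.

\subsection{Organization of the paper}
Section~\ref{se:back} collects the results we quote, and section~\ref{se:post} develops the Postnikov functors. Section~\ref{se:tower} deduces Theorems~\ref{th:main}, \ref{th:range} and~\ref{th:framed} from the suspension theorem. Section~\ref{se:props} treats Adams operations, real realization and the singular example. The suspension theorem is proved in section~\ref{se:freud}, apart from the geometric estimate, which occupies section~\ref{se:double}.

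\section{Background}\label{se:back}

\subsection{Basic setup}\label{se:setup}
Base schemes are Noetherian of finite dimension, and we work with $\infty$-categories. A \emph{sheaf} is a Nisnevich sheaf on smooth $S$-schemes. A \emph{space} is an $\A^1$-invariant sheaf of homotopy types, and $\cH(S)$ is the category of spaces. Homotopy sheaves, connectivity, epimorphisms and classifying objects $BG$ refer to the Nisnevich topology.

Colimits in $\cH(S)$ are universal \cite[Proposition 3.15]{H1}. The localization $\Lmot$ preserves finite products, and $X\ra\Lmot X$ is an epimorphism \cite{MV}. Base change $X\mapsto X_{S'}$ preserves colimits and finite products.

We will use the following observation twice. Suppose $F\ra E\ra B$ is a fiber sequence of pointed sheaves, $F$ and $B$ are spaces, and $B$ is connected. Then $E$ is a space, because $E\ra E^{\A^1}$ is a map over $B$ which is an equivalence on fibers.

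We factor $\Sigma^\infty$ as
\[ \cH(S)_*\stackrel{\Sigma^\infty_s}{\lra}SH^{S^1}(S)\stackrel{\sigma^\infty}{\lra}SH(S). \]
The right adjoints are $\Omega^\infty_s$ and $\omega^\infty$, and $Q_s=\Omega^\infty_s\Sigma^\infty_s$. The functor $\omega^\infty$ preserves colimits, and $\Omega_s^\infty$ preserves sifted colimits of connective objects.

\subsection{Connectivity}\label{se:conn}
Over a perfect field we use these results of Morel \cite{M1,M2}.
\begin{enumerate}[(M1)]
\item $\Lmot$ preserves connectivity of sheaves of spectra, and $\omega^\infty\Sigma^{r,r}\Sigma^\infty U_+$ is connective for all $r\in\Z$ and all smooth $U$. A pointed space is connected if its sections over all finitely generated fields are connected.
\item The sheaves $\pi_iX$, $i\geq1$, of a pointed space are strongly $\A^1$-invariant. Conversely, a connected pointed sheaf with this property is a space. Strongly invariant sheaves are closed under kernels. The abelian ones are strictly invariant and are closed under cokernels.
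\item If $X$ is a connected pointed space then so is $\Omega^{1,1}X$, and its homotopy sheaves are the contractions $(\pi_iX)_{-1}$. Contraction is exact. If $N$ is strictly invariant and $N_{-1}=0$, then $N(U)=N(V)$ for every dense open $V\subseteq U$.
\end{enumerate}

Let $\cl{p,q}\subseteq SH^{S^1}(k)$ be the class generated under colimits and extensions by the objects $\Sigma^{p-q}\Sigma_s^\infty(\Gm^{\wedge q}\wedge U_+)$. Its members are $(p-q)$-connective. If $D$ is closed of codimension at least $c$ in a smooth scheme $U$, then
\begin{equation}\label{eq:purity}
\Sigma^\infty_s\bigl(U/(U-D)\bigr)\in\cl{2c,c}.
\end{equation}
To see this, stratify $D$ by smooth schemes with trivial normal bundles and apply homotopy purity \cite{MV}.

A spectrum in $SH(k)$ is \emph{very effective} if it is generated under colimits and extensions by the $\Sigma^\infty U_+$. By \cite[Proposition 4]{B1}, $f_0E$ is very effective whenever $\omega^\infty E$ is connective. So $f_0KGL$ and $\Sigma^{-j,-j}f_j\one$ are very effective.

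\subsection{Eilenberg-MacLane spaces}
Write $\Z(j)$ for the sheaf of spectra $\omega^\infty\Sigma^{0,j}\HZ$. We quote the following.

\begin{thm}\label{th:inputs}
Let $S$ be admissible.
\begin{enumerate}[(a)]
\item The unit maps give $s_0\one\he\HZ\he s_0KGL$. These spectra and $f_0KGL$ are pulled back from $\Spec\Z$. The tower of $S^1$-spectra $\omega^\infty f_nKGL$ has zero limit.
\item $\Z(j)=0$ for $j<0$, $\Z(0)=\Z$, and $\Z(j)[j]$ is connective. As a Nisnevich sheaf of spectra, $\Z(j)$ is pulled back from $\Spec\Z$.
\item $s_iMGL$ is a finite sum of copies of $\Sigma^{2i,i}\HZ$.
\end{enumerate}
\end{thm}

For (a) see \cite{Le}, \cite[Theorem B.4]{BHy}, \cite[Theorem 1.1]{B2} and \cite[Theorem 1.1]{BEM}. The connectivity in (b) is from \cite{Ge}. The last assertion of (b) says that, on henselian local rings of smooth $S$-schemes, motivic cohomology is left Kan extended from smooth $\Z$-algebras; see \cite[\S7.1]{BEM}, or \cite[Corollary 2.12]{Bo} together with \cite{BK}. Part (c) is \cite[Theorem 7.3]{BHp}.

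Call $E\in SH(\Z)$ \dfn{$c$-elementary} if it is a finite extension of spectra $\Sigma^{u,v}\HZ$ with $u-v\geq c$.

\begin{lemma}\label{le:elem}
Let $S$ be admissible.
\begin{enumerate}[(a)]
\item If $E$ is $c$-elementary with $c\geq0$, then $\omega^\infty E_S$ is $c$-connective and $(\Omega^\infty E)_S\he\Omega^\infty(E_S)$.
\item $\one/f_{j+1}\one$ is $0$-elementary, and its formation commutes with base change to $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem~\ref{th:inputs}(b), $\omega^\infty E_S$ is $c$-connective and is the sheaf pullback of $\omega^\infty E$. Sheaf pullback preserves colimits and finite products, so it commutes with $\Omega^\infty_s$ on connective objects. This gives (a).

For (b), let $I$ be the fiber of $\one\ra MGL$; it is $1$-effective. There are cofiber sequences $I^{\wedge s+1}\ra I^{\wedge s}\ra I^{\wedge s}\wedge MGL$. The last term is a sum of spectra $\Sigma^{2i-s,i}MGL$ with $i\geq s$, finitely many for each $i$. By Theorem~\ref{th:inputs}(c), $\one/f_{j+1}\one$ is therefore a finite extension of spectra $\Sigma^{2i-s,i}\HZ$ with $s\leq i\leq j$. The pullback of such an extension is right orthogonal to $(j+1)$-effective spectra, and the pullback of $f_{j+1}\one$ is $(j+1)$-effective.
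\end{proof}

\subsection{Framed correspondences}\label{se:fr}
Fix $n\geq1$ and a smooth scheme $Y$ over a perfect field. Let $F_m(U)$ be the set of triples $(Z,\varphi,g)$ of the following kind. First, $Z\subseteq\A^m_U$ is a closed subscheme which is finite over $U$. Second, $(\varphi,g)$ is the germ along $Z$ of a map $W\ra\A^{n+m}\times Y$, where $W$ is an \'etale neighborhood of $Z$ and $\varphi^{-1}(0)=Z$ as schemes. Adjoining a new coordinate to both $\A^m$ and $\varphi$ gives a map $F_m\ra F_{m+1}$.

Voevodsky's lemma \cite[\S3]{GP} describes the sections over $U$ of a sheaf quotient $X/(X-\Gamma)$. They are the germs, along closed subsets $Z\subseteq U$, of maps to $X$ under which $\Gamma$ has preimage $Z$. In particular $F_0\he S^{2n,n}\wedge Y_+$.

\begin{thm}\label{th:GP}
The map $F_0\ra\colim_mF_m$ is motivically equivalent to the unit map $S^{2n,n}\wedge Y_+\ra Q(S^{2n,n}\wedge Y_+)$.
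\end{thm}

This is \cite[Theorem 4.1]{GP} for infinite fields. For all perfect fields see \cite[\S2.4 and \S3]{E2}, where the colimit is written $\mathrm h^{\mathrm{efr}}(Y,\mathcal O^n)$.

\section{Motivic Postnikov-section functors}\label{se:post}

\subsection{Generalities}
We begin over any base. A space is \dfn{$(p,q)$-null} if it is $L^{p,q}$-local. For a connected pointed space, or for a group, this means that $\Omega^{p,q}$ of it is contractible. Null spaces are closed under exponentiation, so $L^{p,q}$ preserves finite products.

The projections $S^{p,q}\times U\ra U$ generate a factorization system \cite[5.5.5.7]{Lu}. Its left class is their closure under composition, cobase change and colimits of arrows. We call the maps in this class \dfn{$(p,q)$-cellular}. The map $X\ra L^{p,q}X$ is cellular, and maps in the right class have null fibers.

A map is \dfn{$(p,q)$-acyclic} if all of its base changes are $L^{p,q}$-equivalences. For a map $X\ra *$ this agrees with the earlier definition.

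\begin{prop}\label{pr:calc}\mbox{}\par
\begin{enumerate}[(a)]
\item Acyclic maps are closed under composition, base change, cobase change, colimits, and pushout-products with arbitrary maps. Cellular maps are acyclic.
\item If $Y'\ra Y$ is an epimorphism, then $X\ra Y$ is acyclic if and only if its base change to $Y'$ is. In particular, a map to a connected pointed space is acyclic if and only if its fiber is.
\item If $q'\geq q$ and $p'-q'\geq p-q$, then $L^{p',q'}$-equivalences are $L^{p,q}$-equivalences.
\item The join of a $(p,q)$-acyclic space and a $(p',q')$-acyclic space is $(p+p'+1,q+q')$-acyclic.
\item A $(p,q)$-cellular map $f$ is an epimorphism. Over a perfect field, the fiber of $\Sigma^\infty_sf_+$ lies in $\cl{p,q}$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Composition and base change are clear. By universality, a base change of a colimit (or cobase change) of maps is a colimit (or cobase change) of base changes of those maps. The $L^{p,q}$-equivalences are closed under both operations. Since the generating projections are acyclic, so are all cellular maps.

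Next, if $f$ and $gf$ are acyclic then so is $g$, by two-out-of-three. Given an acyclic $f\colon X\ra Y$ and any $A\ra B$, apply this to
\[ X\times B\lra (X\times B)\amalg_{X\times A}(Y\times A)\lra Y\times B. \]
This handles pushout-products.

(b) The map is the colimit of its base changes to the \v Cech nerve of $Y'\ra Y$.

(c) The sphere $S^{p',q'}$ has the form $S^{p,q}\wedge B$, so it is $(p,q)$-acyclic.

(d) The map $X*X'\ra *$ is the pushout-product of the cellular maps $X\ra *$ and $X'\ra *$. By (a) it suffices to treat generating projections, and $S^{p,q}*S^{p',q'}\he S^{p+p'+1,q+q'}$.

(e) Both properties hold for the generators and are preserved by the three operations.
\end{proof}

\subsection{Perfect fields}
In the next two lemmas the base is a perfect field. The first says that connectivity and weight can be checked separately.

\begin{lemma}\label{le:decouple}
Let $X$ be a pointed space and let $m=p-q\geq1$.
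\begin{enumerate}[(a)]
\item $X$ is $(m,0)$-acyclic if and only if it is $(m-1)$-connected.
\item If $X$ is $(m-1)$-connected, then $L^{p,q}X\he L^{q,q}X$ and this space is $(m-1)$-connected.
\item $X$ is $(p,q)$-acyclic if and only if it is $(m-1)$-connected and $(q,q)$-acyclic.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Null spaces for $S^m$ are $(m-1)$-truncated, which gives one direction. For the other, we first show that an acyclic $X$ is connected, by an argument from \cite{BRS}. Put $C_0=\pi_0X$, and let $C_{i+1}$ be the sheaf of sets which coequalizes the two evaluations $C_i^{\A^1}\rightrightarrows C_i$. Then $\colim C_i$ is an $\A^1$-invariant sheaf of sets, hence null. It is a quotient of $X$, so it is a point.

We claim that $C_i(K)=\pi_0X(K)$ for all fields $K$. Assume this for $i$. A section of $C_i$ over $\A^1_K$ lifts to $X$ over a dense open set, and over the henselization of each missing point. The lifts are homotopic over the fraction fields of these henselizations, so they glue. As $X$ is $\A^1$-invariant, the two endpoints of the section agree. Hence $C_{i+1}(K)=C_i(K)$. The claim follows, and $X$ is connected by (M1). Now $\tau_{\leq m-1}X$ is a null space by (M2), so it is contractible.

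(b) Let $Z=L^{p,q}X$. The map $X\ra Z$ is an $L^{m,0}$-equivalence, so $Z$ is $(m-1)$-connected by (a). Since $\Omega^{p,q}Z\he *$, (M3) shows that $(\pi_iZ)_{-q}$ vanishes for $i\geq m$, and hence for all $i$. So $Z$ is $(q,q)$-null. The map $X\ra Z$ is also an $L^{q,q}$-equivalence, which proves (b). Part (c) follows.
\end{proof}

\begin{lemma}\label{le:loops}
Let $X$ be pointed, connected and $(q,q)$-acyclic. If the sheaf $\pi_0L^{q,q}\Omega X$ is strongly invariant, then $\Omega X$ is $(q,q)$-acyclic. In particular, if $p-q\geq2$ then $\Omega$ takes $(p,q)$-acyclic spaces to $(p-1,q)$-acyclic spaces.
\end{lemma}

\begin{proof}
The space $G=L^{q,q}\Omega X$ is a group, and $BG$ is a space by (M2). Comparing bar constructions shows that $X\ra BG$ is an $L^{q,q}$-equivalence. By (M3), $\Omega^{q,q}BG$ is connected, and its loop space is $\Omega^{q,q}G\he *$. So $BG$ is null as well as acyclic, and $G\he *$. If $p-q\geq2$ then $\Omega X$ and $G$ are connected, and Lemma~\ref{le:decouple} gives the last statement.
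\end{proof}

The next result is proved in section~\ref{se:freud}, along with Theorem~\ref{th:freud}.

\begin{prop}\label{pr:infloop}
Let $k$ be perfect and $p\geq q\geq1$. If $E\in SH(k)$ is very effective, then $\Omega^\infty\Sigma^{p,q}E$ is $(p,q)$-acyclic.
\end{prop}

\subsection{Change of base}
Base change does not preserve fiber sequences in general. The following criterion is enough for our purposes.

\begin{prop}\label{pr:spread}
Let $f\colon X\ra Y$ be a map of pointed spaces over $\Z$, with $Y$ connected. Suppose that for every prime field $k$, the map $f_k$ is $(p,q)$-acyclic and the sheaf $\pi_0((\Omega Y)_k)$ is strongly invariant. Then $f_S$ is $(p,q)$-acyclic for every base $S$.
\end{prop}

\begin{proof}
Let $G=\Omega Y$ and let $F$ be the fiber of $f$. Then $f_S$ is the realization of the map of bar constructions $G_S^\bullet\times F_S\ra G_S^\bullet$. Base change preserves acyclic spaces, so it suffices to show that $F$ is acyclic.

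Over a prime field $k$, form the two realizations in sheaves. This gives a fiber sequence $F_k\ra F_k/G_k\ra BG_k$. Its base is a space by (M2), and so its middle term is a space by section~\ref{se:setup}. Hence $F_k$ is the fiber of $f_k$, and it is acyclic.

Put $Z=L^{p,q}F$. Restriction to $\Q$ or to $\Z_{(\ell)}$ preserves null spaces, by continuity. So $Z_\Q$ is both null and acyclic, and $Z_\Q\he *$. Now work over $\Z_{(\ell)}$, with closed point $i$. The localization theorem \cite[\S3, Theorem 2.21]{MV} gives $Z\he i_*i^*Z$. The functor $i_*$ is conservative and commutes with $(-)^{S^{p,q}}$, so $i^*Z$ is null. It is also acyclic, being $L^{p,q}$-equivalent to $i^*F$. Thus $Z$ is contractible over each $\Z_{(\ell)}$, and hence over $\Z$.
\end{proof}

\section{The Postnikov tower for $\KK$}\label{se:tower}

Throughout this section we assume Theorem~\ref{th:freud} and Proposition~\ref{pr:infloop}. Put
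\[ B_n=\Omega^\infty(f_0KGL/f_{n+1}KGL). \]
Over a regular base we have $\KK\he\Omega^\infty f_0KGL$ \cite[\S4, Theorem 3.13]{MV}, so there is a map $\KK\ra B_n$.

\begin{prop}\label{pr:twomaps}
Let $S$ be admissible.
\begin{enumerate}[(a)]
\item For $0\leq j<n$, the map $S^{2n,n}\ra\Omega^\infty\Sigma^{2n,n}(\one/f_{j+1}\one)$ is $(2n+j+1,n+j+1)$-acyclic.
\item For $n\geq0$, the map $\KK\ra B_n$ is $(2n+2,n+1)$-acyclic.
\end{enumerate}
\end{prop}

\begin{proof}
The map in (b) is a map of groups over $B_0=\Z$. So it is a sum of translates of $BGL\ra\Omega^\infty(f_1KGL/f_{n+1}KGL)$, and we work with this map instead. In both cases the target is $\Omega^\infty$ of a $1$-elementary spectrum. By Lemma~\ref{le:elem} the target is connected, and both it and its loop space commute with admissible base change. Proposition~\ref{pr:spread} therefore reduces us to the case of a perfect field.

In (b) the fiber is $\Omega^\infty\Sigma^{2n+2,n+1}f_0KGL$, so Proposition~\ref{pr:infloop} applies.

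In (a) the map factors through $QS^{2n,n}$. The first factor is $(4n-1,2n)$-acyclic by Theorem~\ref{th:freud}. This is enough, because $2n\geq n+j+1$ and $2n-1\geq n$. The second factor has fiber $\Omega^\infty\Sigma^{2n,n}f_{j+1}\one$. Since $\Sigma^{-j-1,-j-1}f_{j+1}\one$ is very effective, Proposition~\ref{pr:infloop} applies again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
We have $\Z(j)=0$ for $j<0$, and $\Z(0)$ is discrete. So $K(\Z(j),2j)$ is $P_{2n}$-local for $j\leq n$, and therefore $B_n$ is too. Proposition~\ref{pr:twomaps} now gives
\[ P_{2n}(S^{2n,n})\he K(\Z(n),2n),\qquad P_{2n}(\KK)\he B_n. \]
The fiber of $B_n\ra B_{n-1}$ is $\Omega^\infty s_nKGL=K(\Z(n),2n)$. The map $\beta^n$ is obtained from the unit $\one\ra f_0KGL$ and the periodicity $\Sigma^{2n,n}f_0KGL\he f_nKGL$. So it lifts to this fiber as the map induced by the unit $\one\ra\HZ$. That map is the $P_{2n}$-localization of $S^{2n,n}$.
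\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:range}]
For (a) take $j=m-n$ in Proposition~\ref{pr:twomaps}(a). The target is $(m+1,m+1)$-null by the definition of $f_{j+1}$.

For (b) put $Z=L^{m+1,m+1}S^{2n,n}$. The spaces $K(\Z(r),2r)$ are null for $r\leq m$. So in weights at most $2n$, the spaces $Z$ and $Z\times Z$ have the motivic cohomology of $S^{2n,n}$ and $S^{2n,n}\times S^{2n,n}$. The fundamental class $x\in H^{2n,n}(Z)$ thus satisfies $x^2=0$. A multiplication $\mu$ on $Z$ would have $\mu^*x=x_1+x_2$, and so $0=\mu^*x^2=2x_1x_2$. But $x_1x_2$ generates a free $H^{0,0}(S)$-module.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:framed}]
The forgetful functor from framed motivic spaces to spaces preserves sifted colimits and commutes with base change \cite{E1}, \cite[Lemma 16]{H2}. Over a perfect field, grouplike framed spaces are infinite $\mathbb P^1$-loop spaces, and $\Qfr S^{p,q}\he QS^{p,q}$ \cite[Theorem 3.5.14]{E1}.

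Over $\Z$ the space $Y=\Qfr S^{p,q}$ is connected: since $S^{p,q}$ is a suspension, $Y$ is a bar construction. Its loop space is a grouplike framed space, and remains one over each prime field. So $\pi_0((\Omega Y)_k)$ is strictly invariant. Now apply Theorem~\ref{th:freud} and Proposition~\ref{pr:spread}.
\end{proof}

\section{Properties of the tower}\label{se:props}

\subsection{Adams operations}
We prove Corollary~\ref{co:tower}. The layers have been identified, and the limit is $\KK$ by Theorem~\ref{th:inputs}(a). The operation $\psi^k$ is a pointed self-map of $\KK$ with $\psi^k\beta^n=k^n\beta^n$ \cite{R}. It acts on the tower because $P_{2n}$ is a functor. As in \cite[\S5]{D}, the action on a layer is detected on the sphere. Indeed, writing $K_n=K(\Z(n),2n)$, we have
\[ [K_n,K_n]_*\cong[S^{2n,n},K_n]_*\cong[S^{2n,n},B_n]_* \]
by Theorem~\ref{th:main}. The action corresponds to $k^n\beta^n$, so it is multiplication by $k^n$.

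\subsection{Real realization}
Let $S=\Spec\R$. Taking complex points gives a functor to $\Z/2$-spaces which preserves colimits and finite products. It takes each $S^{p,q}$ to the representation sphere of the same name, and it takes smooth schemes to equivariant CW-complexes. So the two maps of Proposition~\ref{pr:twomaps}, with $j=0$, become equivalences for Dugger's functor $P_{2n}$.

The space $K(\Z(n),2n)$ realizes to the equivariant Eilenberg-MacLane space, by its description through symmetric powers (cf.\ \cite[\S4]{HO}). Moreover $B_{n-1}$ is the quotient of $B_n$ by an action of $K(\Z(n),2n)$, so this fiber sequence survives realization. Thus Theorem~\ref{th:main} realizes to \cite[Theorem 1.1]{D}.

\begin{example}\label{ex:singular}
Theorem~\ref{th:main}(a) fails for $n=1$ over the normal scheme
\[ S=\Spec\C[[x,y,z]]/(x^4+y^4+z^4). \]
The space $P_2(S^{2,1})$ is connected and $S$ is henselian local. So it is enough to see that $H^{2,1}(S)\neq0$.

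The blow-up $\tilde S$ of the closed point is regular. Its exceptional curve $C$ is a plane quartic with conormal bundle $\omega_C$. By cdh descent \cite[Theorem 1.1]{BEM}, $H^{2,1}(S)$ surjects onto the kernel of $\Pic\tilde S\ra\Pic C$. Now $\Pic\tilde S$ is the limit of the Picard groups of the thickenings $rC$, and the transition maps are onto. The kernel of $\Pic(2C)\ra\Pic C$ is $H^1(C,\omega_C)\neq0$.
\end{example}

\section{The suspension theorem}\label{se:freud}

From here on the base is a perfect field. We factor $X\ra QX$ through $Q_sX$ and proceed in four steps.
\begin{enumerate}[(1)]
\item We estimate $X\ra Q_sX$ in terms of $\Omega X$.
\item We remove the hypothesis on $\Omega X$. The difficult case is $p-q=1$.
\item We estimate $\Gm$-stabilization of $S^1$-spectra.
\item We assemble the pieces.
\end{enumerate}
Step 3 rests on the following result, which is proved in section~\ref{se:double}.

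\begin{thm}\label{th:double}
Let $X=S^{2n,n}\wedge Y_+$, with $n\geq1$ and $Y$ smooth. Then $\Sigma^\infty_s(QX/X)$ lies in $\cl{4n,2n}$.
\end{thm}

\subsection{Step 1}
Here we allow $q=0$.

\begin{lemma}\label{le:james}
Let $p>q\geq0$. If $X$ is pointed and connected and $\Omega X$ is $(p-1,q)$-acyclic, then $X\ra Q_sX$ is $(2p-1,2q)$-acyclic.
\end{lemma}

\begin{proof}
Let $CX$ be the free commutative monoid in $\cH(k)$ on the pointed space $X$. It is connected, so its deloopings are spaces by (M2). Comparing universal properties gives $CX\he Q_sX$.

Write $e$ for the map $*\ra X$. The word-length filtration of $CX$ begins with $X$. Its $j$th stage is attached by a cobase change of $(e^{\square j})_{h\Sigma_j}$, where $\square$ is the pushout-product. By Proposition~\ref{pr:calc}(a) it is enough to treat the map $e^{\square2}\colon X\vee X\ra X\times X$. By universality of colimits its fiber is the join $\Omega X*\Omega X$. Now use Proposition~\ref{pr:calc}(b,d).
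\end{proof}

Every pointed space is $(0,0)$-acyclic. So the case $(p,q)=(1,0)$ shows that $X\ra Q_sX$ has connected fiber whenever $X$ is connected. This recovers the surjectivity of the Hurewicz map \cite{CH}.

\begin{lemma}\label{le:sloop}
If $p\geq q$ and $E\in\cl{p,q}$, then $\Omega^\infty_sE$ is $(p,q)$-acyclic.
\end{lemma}

\begin{proof}
Consider the class of connective $E$ for which $\Omega_s^\infty E$ is acyclic. It is closed under finite sums and sifted colimits, hence under all colimits. Given an extension $E'\ra E\ra E''$ of connective objects, the map $\Omega^\infty_sE\ra\Omega^\infty_sE''$ is an epimorphism. Its base change along itself is a projection with fiber $\Omega^\infty_sE'$. So the class is closed under extensions.

It remains to treat $E=\Sigma^\infty_sA$ for $A=S^{p,q}\wedge U_+$. The map $*\ra\Sigma A$ is acyclic, being a cobase change of $A\ra *$. Thus $\Omega\Sigma A$ is acyclic, and by Lemma~\ref{le:james} so is $\Sigma A\ra Q_s\Sigma A$. The composite $*\ra Q_s\Sigma A$ is then acyclic, and its fiber is $Q_sA$.
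\end{proof}

\subsection{Step 2}
We first treat spaces of bounded weight. Their fundamental groups act nilpotently.

\begin{lemma}\label{le:nilp}
Let $X$ be pointed, connected and $(1,1)$-acyclic. Suppose $\pi=\pi_1X$ acts on a strictly invariant sheaf $M$ with $M_{-r}=0$ for some $r$. Then $M$ has a finite filtration by $\pi$-stable strictly invariant subsheaves, with trivial action on the graded pieces.
\end{lemma}

\begin{proof}
Assume $M\neq0$, and let $s$ be maximal with $N=M_{-s}\neq0$. By (M3), $N$ inverts dense open immersions as well as the projections $U\times\A^1\ra U$. The same then holds for the sheaf $\mathcal G$ of automorphisms of $N$.

A $\mathcal G$-torsor has a section over a dense open set. That section extends uniquely, since it does so wherever the torsor is trivial. So all $\mathcal G$-torsors are trivial, and $B\mathcal G$ is a $(1,1)$-null space. The map $X\ra B\mathcal G$ is therefore null-homotopic, and $\pi$ acts trivially on $N$.

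The sheaf of invariants $M^\pi$ is the kernel of a map from $M$ to the sheaf of functions $\pi\ra M$. This sheaf of functions is strictly invariant, being $\pi_1$ of the mapping space from $\pi$ to $BM$. So $M^\pi$ is strictly invariant, and $(M^\pi)_{-s}=N^\pi=N$. Hence $(M/M^\pi)_{-s}=0$, and we finish by induction on $s$.
\end{proof}

\begin{lemma}\label{le:bounded}
Let $q\geq1$, and let $X$ be pointed, connected, $(q,q)$-acyclic and $(2q,2q)$-null. Then $\Omega X$ is $(q,q)$-acyclic.
\end{lemma}

\begin{proof}
Factor $*\ra X$ as a $(q,q)$-cellular map $*\ra Y$ followed by a map $Y\ra X$ with $(q,q)$-null fiber $Z$. The map $\Omega X\ra Z$ is a base change of $*\ra Y$, so $Z\he L^{q,q}\Omega X$. The space $Y$ is connected. Hence $\pi_0Z=\pi/A$, where $\pi=\pi_1X$ and $A$ is the image of $\pi_1Y$. This image is normal, since $\Omega X\ra Z$ is a map of groups. By Lemma~\ref{le:loops} we need only show that $\pi/A$ is strongly invariant.

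The space $\Omega Y$ is $(q,q)$-acyclic. So by Lemma~\ref{le:james} the map $Y\ra Q_sY$ is an $L^{2q,2q}$-equivalence with connected fiber. Thus $Y\ra X$ factors through $Q_sY$, and $A$ is the image of the abelian sheaf $\pi_1Q_sY$. By (M2), $A$ is strictly invariant. Also $A_{-2q}\subseteq\pi_{-2q}=1$.

Apply Lemma~\ref{le:nilp} to the conjugation action on $A$. It shows that $\pi/A$ is obtained from $\pi$ by dividing finitely many times by a central strictly invariant subsheaf. If $A'\subseteq\pi'$ is such a subsheaf, there is a fiber sequence $B\pi'\ra B(\pi'/A')\ra K(A',2)$. By section~\ref{se:setup}, each division therefore preserves strong invariance.
\end{proof}

\begin{prop}\label{pr:s1}
If $p>q\geq1$ and $X$ is pointed and $(p,q)$-acyclic, then $X\ra Q_sX$ is $(2p-1,2q)$-acyclic.
\end{prop}

\begin{proof}
For $p-q\geq2$, combine Lemmas~\ref{le:loops} and~\ref{le:james}. Suppose $p=q+1$, and put $X'=L^{2q+1,2q}X$. By Lemma~\ref{le:decouple}, $X'$ satisfies the hypotheses of Lemma~\ref{le:bounded}. So $X'\ra Q_sX'$ is $(2q+1,2q)$-acyclic by Lemma~\ref{le:james}, and the same holds for the composite $X\ra Q_sX'$.

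Let $F\ra F'\ra F''$ be the fiber sequence formed by the fibers of
\[ X\ra Q_sX,\qquad X\ra Q_sX',\qquad Q_sX\ra Q_sX'. \]
We have just seen that $F'$ is $(2q+1,2q)$-acyclic. By Proposition~\ref{pr:calc}(e), $F''=\Omega^\infty_sE$ with $E\in\cl{2q+1,2q}$. So $F''$ is connected, and $\Omega F''$ is $(2q,2q)$-acyclic by Lemma~\ref{le:sloop}.

The map $F\ra F'$ is a base change of $*\ra F''$, so $F$ is $(2q,2q)$-acyclic. It is also connected, by the remark after Lemma~\ref{le:james}. Lemma~\ref{le:decouple}(c) completes the proof.
\end{proof}

\subsection{Step 3}
We now linearize Theorem~\ref{th:double}.

\begin{prop}\label{pr:gm}
If $q\geq1$ and $E\in\cl{p,q}$, then the cofiber of $E\ra\omega^\infty\sigma^\infty E$ lies in $\cl{p+2q,2q}$.
\end{prop}

\begin{proof}
The cofiber is an exact, colimit-preserving functor of $E$. So we may take $p=2q$ and $E=\Sigma^\infty_sX$, with $X=S^{2q,q}\wedge Y_+$. Put $M=\omega^\infty\Sigma^\infty X$, which is connective by (M1).

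For a finite pointed set $K$, let $\Gamma(K)$ be the cofiber of
\[ \Sigma^\infty_s(X\wedge K)\lra\Sigma^\infty_s\Omega^\infty_s(M\wedge K). \]
Theorem~\ref{th:double}, applied to a disjoint union of copies of $Y$, shows that $\Gamma(K)\in\cl{4q,2q}$. Also $\Gamma(*)=0$.

Apply $\Gamma$ levelwise to the simplicial set $\Delta^r/\partial\Delta^r$. The realization $C_r$ is the cofiber of $\Sigma^rE\ra\Sigma^\infty_s\Omega^\infty_s\Sigma^rM$. The $j$th layer of its skeletal filtration is the $j$-fold suspension of a retract of a value of $\Gamma$, and it vanishes for $j<r$. Hence $\Sigma^{-r}C_r\in\cl{4q,2q}$. Finally $M=\colim_r\Sigma^{-r}\Sigma^\infty_s\Omega^\infty_s\Sigma^rM$, so the cofiber of $E\ra M$ is $\colim_r\Sigma^{-r}C_r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:infloop}]
We have $\cl{p+2q,2q}\subseteq\cl{p,q}$. So Proposition~\ref{pr:gm} shows that $\omega^\infty\Sigma^{p,q}E\in\cl{p,q}$ when $E=\Sigma^\infty U_+$, and hence whenever $E$ is very effective. Now apply Lemma~\ref{le:sloop}.
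\end{proof}

\subsection{Step 4}
We can now prove the first half of Theorem~\ref{th:freud}. Let $X$ be as in that theorem. Then $\Sigma^\infty_sX\in\cl{p,q}$ by Proposition~\ref{pr:calc}(e), and $QX$ is connected. By Proposition~\ref{pr:gm} and Lemma~\ref{le:sloop}, the fiber of $Q_sX\ra QX$ is $(p+2q-1,2q)$-acyclic. Together with Proposition~\ref{pr:s1}, this shows that $X\ra QX$ is $(a,2q)$-acyclic.

The second half needs one more lemma.

\begin{lemma}\label{le:gmloops}
If $q\geq2$ and $p-q\geq2$, then $\Omega^{1,1}$ takes pointed $(p,q)$-acyclic spaces to $(p-1,q-1)$-acyclic spaces.
\end{lemma}

\begin{proof}
Let $Y_0$ be such a space, and let $Y_{i+1}$ be the fiber of $Y_i\ra QY_i$. The hypotheses give $a-2q\geq p-q+1$. So by the first half of the theorem and induction, $Y_i$ is $(p+i,q)$-acyclic.

The map $\Omega^{1,1}Y_{i+1}\ra\Omega^{1,1}Y_i$ is a base change of $*\ra\Omega^{1,1}QY_i$. The target here is connected, and its loop space $\Omega^\infty\Sigma^{-2,-1}\Sigma^\infty Y_i$ is $(q-1,q-1)$-acyclic by Proposition~\ref{pr:infloop}. Hence $L^{q-1,q-1}\Omega^{1,1}Y_i$ is independent of $i$. By (M3) and Lemma~\ref{le:decouple}(b), its connectivity tends to infinity with $i$. So it is contractible, and Lemma~\ref{le:decouple}(c) applies.
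\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{th:freud}]
The space $\Sigma^{2,1}X\he\Gm*X$ is $(p+2,q+1)$-acyclic. So the fiber $F_2$ of $\Sigma^{2,1}X\ra Q\Sigma^{2,1}X$ is $(a+4,2q+2)$-acyclic. Since $a>2q$, Lemmas~\ref{le:gmloops} and~\ref{le:loops} show that $\Omega^{2,1}F_2$ is connected and that its loop space is $(a+1,2q+1)$-acyclic.

Let $F_1$ and $F$ be the fibers of $X\ra\Omega^{2,1}\Sigma^{2,1}X$ and $X\ra QX$. There is a fiber sequence $F_1\ra F\ra\Omega^{2,1}F_2$. So $F_1\ra F$ is $(a,2q)$-acyclic, and $F_1$ is acyclic because $F$ is.
\end{proof}

\section{Double points of framed correspondences}\label{se:double}

It remains to prove Theorem~\ref{th:double}. We keep the notation of section~\ref{se:fr}. We regard the $F_m$ as presheaves on smooth \emph{affine} schemes, which does not change $\cH(k)$. The coordinates on $\A^m$ are written $t$.

Call a map of presheaves \dfn{negligible} if the cofiber of the induced map in $SH^{S^1}(k)$ lies in $\cl{4n,2n}$. Negligible maps are closed under composition, colimits and retracts. By (\ref{eq:purity}), they include the open immersions whose complement has codimension at least $2n$.

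Let $F_m'\subseteq F_m$ consist of the triples for which $Z\ra U$ is a closed immersion. Let $X_m$ be the scheme of triples $(A,b,y)$, where $A\colon\A^m\ra\A^{n+m}$ is an injective linear map, $b\in\A^{n+m}$ and $y\in Y$. Let $\Gamma_m\subseteq X_m$ be the locus where $b$ lies in the image of $A$; it has codimension $n$. Put $T_m=X_m/(X_m-\Gamma_m)$.

By Voevodsky's lemma, the formulas $\varphi=At+b$ and $g=y$ define a map $T_m\ra F_m'$. These maps are compatible as $m$ increases, and $T_0=F_0$. By Theorem~\ref{th:GP} it is enough to show that each map in
\[ T_0\lra T_m\lra F_m'\lra F_m \]
is negligible. We treat them from right to left.

\begin{prop}\label{pr:perturb}
The inclusion $F_m'\ra F_m$ is negligible.
\end{prop}

\begin{proof}
For $x=(Z,\varphi,g)\in F_m(U)$, let $D(x)\subseteq U$ be the closed set over which the fiber of $Z$ has length at least two. Then $U\times_{F_m}F_m'=U-D(x)$. So the inclusion is the colimit of the maps $U-D(x)\ra U$, taken over the category $\mathcal E$ of pairs $(U,x)$. The set $D(x)$ may have small codimension. We repair this by a functorial perturbation.

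\emph{The perturbation.} Let $\Lambda$ be the vector space of affine-linear maps $\lambda\colon\A^m\ra\A^{n+m}$. Let $H$ be the henselization of $U\times\Lambda$ along $U\times0$. Represent $(\varphi,g)$ on an affine neighborhood $W$, and consider the zero scheme of $\varphi+\lambda(t)$ on $W\times_UH$. Its restriction to $U\times0$ is $Z$, which is finite. By Zariski's main theorem and lifting of idempotents, the zero scheme has a unique open and closed subscheme $\tilde Z$ which is finite over $H$ and restricts to $Z$.

The finite map $\tilde Z\ra\A^m_H$ is a closed immersion, by Nakayama's lemma. Remove from $W\times_UH$ the rest of the zero scheme and the rest of the preimage of $\tilde Z$. What remains is an \'etale neighborhood of $\tilde Z$ in $\A^m_H$. So $(\tilde Z,\varphi+\lambda(t),g)$ defines an element
\[ \hat x\in\colim_NF_m(N), \]
where $N$ runs over the affine \'etale neighborhoods of $U\times0$ in $U\times\Lambda$. It restricts to $x$ on $U\times0$. By the uniqueness of $\tilde Z$, it does not depend on $W$ and is natural in $(U,x)$.

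\emph{The dimension count.} Choose a representative $\tilde x\in F_m(N)$ of $\hat x$ which is given by the formula above on an open subscheme of $W\times_UN$. We claim that $D(\tilde x)$ has codimension at least $2n$ in every fiber of $N\ra U$.

Fix a geometric point $u$ of $U$, so that $W_u$ is \'etale over $\A^m$. If a point of $D(\tilde x)$ lies over $(u,\lambda)$, then one of two things happens:
\begin{enumerate}[(i)]
\item $\varphi+\lambda(t)$ vanishes at two points of $W_u$ with distinct images in $\A^m$;
\item $\varphi+\lambda(t)$ vanishes at a point of $W_u$, and its derivative there kills a tangent line.
\end{enumerate}
An affine-linear map can be given any values at two distinct points. It can also be given any value and any directional derivative at one point. So for fixed points and line, each case imposes $2(n+m)$ independent affine conditions on $\lambda$. The choices in (i) have dimension $2m$, and those in (ii) have dimension $2m-1$. Such $\lambda$ therefore lie in a subset of codimension at least $2n$. Since $N_u\ra\Lambda$ is \'etale, the claim follows.

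\emph{Conclusion.} Let $\mathcal I$ be the category of tuples $(U,x,N,\tilde x)$ in which $\tilde x\in F_m(N)$ represents $\hat x$ and $D(\tilde x)$ has fiberwise codimension at least $2n$. A morphism is a map in $\mathcal E$ together with a compatible map of neighborhoods which respects $\tilde x$.

The codimension condition is stable under pullback in $U$ and under shrinking $N$. So $\mathcal I\ra\mathcal E$ is a cartesian fibration, and by the claim its fibers are nonempty and cofiltered. For $e\in\mathcal E$, the inclusion of the fiber over $e$ into $\mathcal I\times_{\mathcal E}\mathcal E_{e/}$ has a right adjoint, given by pullback. Hence $\mathcal I\ra\mathcal E$ is cofinal.

The zero sections $U\ra N$ and the maps $\tilde x\colon N\ra F_m$ now give maps of arrows
\[ \colim_{\mathcal I}\bigl(U-D(x)\ra U\bigr)\lra\colim_{\mathcal I}\bigl(N-D(\tilde x)\ra N\bigr)\lra\bigl(F_m'\ra F_m\bigr), \]
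and the composite is an equivalence. So $F_m'\ra F_m$ is a retract of a colimit of negligible maps.
\end{proof}

\begin{prop}\label{pr:linear}
The map $T_m\ra F_m'$ is a motivic equivalence.
\end{prop}

\begin{proof}
Let $E$ be either presheaf, and let $E^0\subseteq E$ consist of the elements with $Z\subseteq U\times0$. We first show that $E^0\ra E$ is a motivic equivalence.

Let $\tilde E(U)$ be the set of pairs $(x,\sigma)$, where $x\in E(U)$ and $\sigma\colon U\ra\A^m$ is a map whose graph contains $Z$. Translation by $\sigma$ gives $\tilde E\cong E^0\times\A^1\times\dots\times\A^1$, with $m$ factors of $\A^1$. Pull back $\tilde E\ra E$ along some $x\colon U\ra E$. The result has a section $\sigma_0$, because $Z$ is a closed subscheme of the affine scheme $U$. It contracts onto that section over $U$, by the homotopy $s\sigma+(1-s)\sigma_0$. So $\tilde E\ra E$ is a colimit of $\A^1$-homotopy equivalences, and the assertion follows.

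It remains to compare $T_m^0$ with $(F_m')^0$. Given $(Z,\varphi,g)\in(F'_m)^0(U)$, put
\[ b=\varphi(u,0),\qquad A=\partial_t\varphi(u,0),\qquad y=g(u,0). \]
These are germs along $Z\subseteq U$. The matrix $A$ is injective along $Z$, because the nonempty fibers of $Z\ra U$ are reduced points. With $s$ the coordinate on $\A^1$, set
\[ \varphi_s=b+s^{-1}\bigl(\varphi(u,st)-b\bigr),\qquad g_s=g(u,st). \]
These are germs along $Z\times\A^1$, since $(u,t,s)\mapsto(u,st)$ carries $Z\times\A^1$ into $Z$ and $\varphi(u,st)-b$ vanishes at $s=0$.

Let $\mathfrak a$ be the ideal of $Z\times\A^1$. It contains the coordinates $t$, and it is generated by the components of $\varphi$. We have
\[ \varphi_s\equiv b+At\equiv\varphi \pmod{(t)^2}. \]
So the components of $\varphi_s$ lie in $\mathfrak a$ and generate $\mathfrak a/\mathfrak a^2$. By Nakayama's lemma they generate $\mathfrak a$ near $Z\times\A^1$. Thus $(Z\times\A^1,\varphi_s,g_s)$ is an element of $(F_m')^0(U\times\A^1)$, natural in $U$.

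At $s=1$ this is the given element, and at $s=0$ it is $(Z,At+b,y)$. In particular $(A,b,y)$ lies in $T^0_m(U)$. We have constructed a retraction $(F_m')^0\ra T_m^0$, and an $\A^1$-homotopy showing that it is a homotopy inverse.
\end{proof}

\begin{prop}\label{pr:stiefel}
The map $T_m\ra T_{m+1}$ is negligible.
\end{prop}

\begin{proof}
Put $r=n+m+1$, and let $\rho\colon X_{m+1}\ra\A^r-0$ take the last column of $A$. The group $GL_r$ acts on the pair $(X_{m+1},\Gamma_{m+1})$, compatibly with $\rho$. For a smooth subscheme $B\subseteq\A^r-0$, put
\[ h(B)=\rho^{-1}B/(\rho^{-1}B-\Gamma_{m+1}). \]
Then $T_{m+1}=h(\A^r-0)$. Over the last basis vector $e_r$, the remaining entries in the last row of $(A,b)$ are unconstrained. So $T_m\ra h(\{e_r\})$ is a motivic equivalence.

Let $B_1$ be the hyperplane $x_r=1$, and let $O$ be the open set where $(x_1,\dots,x_{r-1})\neq0$. Unipotent matrices trivialize the family over $B_1\cong\A^{r-1}$. Hence $h(\{e_r\})\ra h(B_1)$ is a motivic equivalence.

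Next, $O=(B_1\cap O)\times\A^1$. Where $x_i\neq0$ for some $i<r$, an elementary matrix carries $(x_1,\dots,x_{r-1},1)$ to $(x_1,\dots,x_r)$. So the family is constant along $\A^1$, locally on $B_1\cap O$. By Zariski descent, $h(B_1\cap O)\ra h(O)$ is a motivic equivalence.

The cofiber of $T_m\ra T_{m+1}$ is therefore the cofiber of
\[ h(B_1)/h(B_1\cap O)\lra h(\A^r-0)/h(O). \]
Both terms have the form $V/(V-D)$, with $V$ smooth and $D$ of codimension $n+(r-1)\geq2n$. Now apply (\ref{eq:purity}).
\end{proof}

Propositions~\ref{pr:perturb}, \ref{pr:linear} and~\ref{pr:stiefel} prove Theorem~\ref{th:double}, and with it all the results of the introduction.

\end{document}
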